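# A PTAS for non-migratory scheduling with precedence constraints on a fixed number of machines

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kulkarni, Li, Tarnawski and Ye gave a $(1+\epsilon)$-approximation for minimizing the makespan of precedence-constrained jobs of arbitrary sizes on $m$ identical machines, with preemption but without migration. Its running time is $n^{(\log n)^{O((m^2/\epsilon^2)\log\log n)}}$. We give a deterministic algorithm with running time $n^{O(m\epsilon^{-4}\log^3(1/\epsilon))}$, which is a polynomial-time approximation scheme (PTAS) for every fixed $m$. It also handles machines of different speeds, and communication delays bounded by a constant times the lengths of the jobs involved. Under Khot's assumption that NP has no randomized subexponential-time algorithms, we show that there is no PTAS on two machines if preemption is forbidden or if delays are unrestricted.

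## 1. Introduction

We are given a set $J$ of $n\ge2$ jobs with sizes $p_j>0$, a strict partial order $\prec$ on $J$, and $m$ machines with speeds $\sigma_1\ge\dots\ge\sigma_m>0$. Each pair $j\prec j'$ has a communication delay $c_{jj'}\ge0$. All data are rational, and $L$ is the input length.

A *schedule* assigns each job $j$ to one machine $i$ and processes it there for total time $p_j/\sigma_i$, in finitely many intervals. A machine processes one job at a time. If $j\prec j'$, then $j'$ starts no earlier than $j$ completes, and at least $c_{jj'}$ later if their machines differ. Let OPT be the minimum makespan.

### Previous results

For identical machines without delays, list scheduling has ratio $2-1/m$ [1]. Kulkarni, Li, Tarnawski and Ye [2] obtained ratio $1+\epsilon$ in time
$$n^{(\log n)^{O((m^2/\epsilon^2)\log\log n)}}.$$
They proved the same bound for integer sizes and delays bounded by a constant. To my knowledge, these are still the best bounds for both problems.

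More is known for unit jobs on identical machines without delays. The approximation scheme of Levey and Rothvoss [3] was made quasi-polynomial by Garg [4]. Li [5] reduced the time to $n^{O(m^4\epsilon^{-3}\log^3\log n)}$, and Das and Wiese [6] gave a simpler quasi-polynomial scheme. After a subexponential exact algorithm [7], two 2026 preprints gave exact polynomial-time algorithms: OpenAI [8] for $m=3$, and Jansen [9] for every fixed $m$.

These unit-job algorithms extend to long jobs *with* migration, by cutting each job into a chain. That reduction does not solve our problem, since forbidding migration can change the optimum by a constant factor [2, Appendix A].

### New results

**Theorem 1.** *Let $0<\epsilon\le1/2$, let $\beta\ge0$ be an integer, and suppose that*
$$c_{jj'}\le\beta\min(p_j,p_{j'})/\sigma_1\qquad\text{for all }j\prec j'.\tag{1}$$
*A schedule of makespan at most $(1+\epsilon)\mathrm{OPT}$ can be computed deterministically in time*
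$$n^{O((1+\beta)\,m\,\epsilon^{-4}\log^3(1/\epsilon))}\,L^{O(1)}.$$

The exponent is linear in $m$, so the algorithm is still quasi-polynomial for polylogarithmically many machines.

**Corollary 2.** *For every fixed $m$, the following problems have a PTAS.*

*(a) Both problems of [2]: identical machines, integer sizes, preemption at integer times, no migration, and either no delays or integer delays bounded by a constant. This includes $Pm|\mathrm{prec},p_j=1,c=1|C_{\max}$.*

*(b) $Qm|\mathrm{prec},\mathrm{pmtn}|C_{\max}$, that is, arbitrary speeds and no delays, with or without migration.*

Levey and Rothvoss [3] and Kulkarni et al. [2] left the non-preemptive problem open. Our second theorem shows, conditionally, that Theorem 1 needs both preemption and a restriction on delays.

**Theorem 3.** *Assume $\mathrm{NP}\not\subseteq\bigcap_{\xi>0}\mathrm{BPTIME}(2^{n^\xi})$. There is no PTAS for*

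*(a) the non-preemptive problem $Pm|\mathrm{prec},p_j\in\{1,2\}|C_{\max}$, for any fixed $m\ge2$;*

*(b) our problem with unrestricted delays, even for unit jobs on two identical machines.*

### Method and credit

We cut time recursively. At each cut we *pin* a constant number of jobs by guessing their machines, start times and completion times. The pins force most other jobs to one side of the cut. The jobs that remain undecided have chains that are short compared with the total size of the jobs pinned or left undecided at this cut.

Two facts make the search polynomial.

- The set of jobs forced into an interval depends only on the pins that have an endpoint inside it. All other pins can be forgotten.
- Cutting at suitable weighted medians keeps the number of these pins constant at every depth. It also lets us round the time windows of the undecided jobs to a constant-size grid.

Every loss is charged to jobs handled at the current cut, so errors do not accumulate with depth.

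Several ingredients come from earlier work. The interval tree and the treatment of short chains by windows and deadlines are from [3]. Guessing in place of LP conditioning, and concentrating on a few critical time points, are from [5]; see also [6]. The earliest-completion-time rule is from [2]. Short descriptions of job sets are central to the exact algorithms [7–10]. Our shifting step is a form of linear grouping [11]. The proof of Theorem 1 does not invoke any theorem of these papers.

## 2. Preliminaries

For $U\subseteq J$, let $p(U)$ be its total size and $\Delta(U)$ the largest total size of a chain in $U$. Put $\bar\sigma=\sum_i\sigma_i$ and $g_j=\beta p_j/\sigma_1$. Then
$$c_{jj'}\le\min(g_j,g_{j'}),\qquad g_j\le m\beta p_j/\bar\sigma.\tag{2}$$
Until Section 7, assume that $1/\epsilon$ is an integer.

To *insert a pause* of length $\ell$ at time $t$ means to postpone all processing after $t$ by $\ell$, on all machines. This preserves feasibility.

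Given a machine assignment and a linear extension of $\prec$, the *greedy schedule* takes the jobs in that order. It gives each job the earliest idle time on its machine after its ready time, which is the earliest start allowed by its predecessors and their delays.

**Lemma 4.** *Take the assignment and the completion order of any schedule. In the resulting greedy schedule, no job completes later than before.*

*Proof.* Use induction along the order. Let $C_j$ and $C'_j$ be the old and new completion times of $j$. Just after placing $j$, let $[t,C'_j]$ be the maximal busy interval of its machine ending at $C'_j$. Every job run in this interval has ready time at least $t$, since otherwise it would have used the idle time just before $t$. By induction, its old start time is also at least $t$. All these jobs therefore ran on this machine within $[t,C_j]$ in the old schedule. Hence $C'_j\le C_j$. ∎

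Suppose now that sizes and speeds are integers, and fix an integer horizon $T$. Divide the time $[0,T]$ of machine $i$ into pieces of length $1/\sigma_i$, called *tokens*. A token performs one unit of work and lies in one *slot* $[\tau,\tau+1]$, with $\tau$ an integer.

A *reference schedule* gives each job $j$ a machine $\mu_j$, a *span* $[s_j,e_j]\subseteq[0,T]$ with integer endpoints, and $p_j$ tokens of $\mu_j$ inside the span. No token is used twice. For $j\prec j'$ we require $e_j\le s_{j'}$, and $e_j+c_{jj'}\le s_{j'}$ if $\mu_j\ne\mu_{j'}$.

**Lemma 5.** *In polynomial time we can compute a number $\theta>0$ and a new instance on the same ordered job set, with at most $m$ machines, such that:*

1. *The new instance satisfies (1), has integer sizes, and has integer speeds at most $m(1+2\beta)/\epsilon^2$.*
2. *A schedule for it of makespan $C$ yields a schedule for the original instance of makespan at most $\theta C$.*
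3. *It has a reference schedule with horizon $T\le(1+6\epsilon)\mathrm{OPT}/\theta\le7mn/\epsilon$.*

*Proof.* Scale sizes and speeds so that $\sigma_1=1$. Then $p(J)/m\le\mathrm{OPT}\le p(J)$. Put
$$\eta=\frac{\epsilon}{m(1+2\beta)},\qquad\theta=\frac{\epsilon\,p(J)}{mn}.$$
We modify the instance and, for the analysis, an optimal schedule.

First delete the machines slower than $\eta$. Their jobs have total size at most $m\eta\,\mathrm{OPT}$. For each such job $j$, insert a pause of length $(1+2\beta)p_j$ at its completion time, and move $j$ to machine 1 in the middle of the pause. This is feasible by (1) and adds at most $\epsilon\,\mathrm{OPT}$ in total.

Next round the speeds down to multiples of $\epsilon\eta$. Both $1$ and $\eta$ are such multiples. Hence $\sigma_1$ is unchanged, and stretching time by the factor $1+\epsilon$ restores feasibility.

Then round the sizes up to multiples of $\epsilon\eta\theta$. The extra work of a job is done in a pause of length at most $\theta$ at its completion time.

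Finally, the start and completion times divide the schedule into at most $2n$ intervals. Append idle time to each to make its length a multiple of $\theta$. Define the spans by the shifted interval boundaries. The total length is now at most
$$(1+\epsilon)^2\mathrm{OPT}+3n\theta\le(1+6\epsilon)\mathrm{OPT}.$$

Take $\theta$ as the unit of time and $\epsilon\eta\theta$ as the unit of work. The schedule assigns tokens to jobs fractionally, respecting machines and spans. By integrality of bipartite flows, there is also an integral assignment. ∎

Sections 3–6 concern this new instance and a fixed horizon $T$.

## 3. Skeletons and plans

Let $h\ge2$ be the least integer with $24h/2^h\le\epsilon$, and set
$$q=2^h=O(\epsilon^{-1}\log(1/\epsilon)),\qquad K=m(1+4\beta)q^2/\epsilon.$$

### Pins and windows

A *pin* is a job $x$ together with a machine $\mu_x$ and a span $[s_x,e_x]$, where $0\le s_x<e_x\le T$ are integers. We identify a pin with its job when convenient. A set of pins on distinct jobs is *ordered* if $x\prec y$ implies $e_x\le s_y$.

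For a set $Y$ of pins and any job $j$, define
$$\rho_Y(j)=\max\bigl(\{0\}\cup\{e_x:x\in Y,\ x\prec j\}\bigr),$$
$$\delta_Y(j)=\min\bigl(\{T\}\cup\{s_x:x\in Y,\ j\prec x\}\bigr).$$
The *window* of $j$ is $W_Y(j)=[\rho_Y(j),\delta_Y(j)]$.

Adding pins can only shrink windows. By transitivity, $\rho_Y$ and $\delta_Y$ are nondecreasing along $\prec$. If $Y$ is ordered, then all windows are nonempty, and the window of each pin of $Y$ contains its span.

### Skeletons

Consider a binary tree whose nodes $v$ carry **open** intervals $I_v=(a_v,b_v)$ with integer endpoints. The root has interval $(-1,T+1)$. A node is a leaf if its interval has length 1. Every other node has an integer *cut* $t_v\in I_v$, and its children have intervals $(a_v,t_v)$ and $(t_v,b_v)$.

Each integer in $[0,T]$ is the cut of exactly one node. Moreover, $t_u\in I_v$ if and only if $u$ lies in the subtree of $v$.

Give each internal node a set $X_v$ of pins on distinct jobs and a pause length $\pi_v\in\{0\}\cup\{g_j:j\in J\}$. Define:

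- $A_v$, the set of pins at proper ancestors of $v$, and $A_v^+=A_v\cup X_v$;
- $P_v$, the set of pins of $A_v$ whose span has an endpoint in $I_v$;
- $S_v=\{j\notin A_v:W_{A_v}(j)\subset I_v\}$, the jobs forced into $I_v$;
- $F_v=\{j\in S_v\setminus X_v:t_v\in W_{A_v^+}(j)\}$, the jobs left undecided at the cut.

This structure is a *skeleton* if every internal node $v$ satisfies the following conditions.

**(S1)** $|X_v|\le3K$ and $|P_v|\le12hK$.

**(S2)** $X_v\subseteq S_v$, and $A_v^+$ is ordered.

**(S3)** If $x\prec y$ belong to $P_v\cup X_v$ and $\mu_x\ne\mu_y$, then $e_x+c_{xy}\le s_y$.

**(S4)** If $x\in X_v$ and $w$ is a proper ancestor of $v$, then $\operatorname{dist}(t_w,[s_x,e_x])\ge g_x-\pi_w$.

Conditions (S3) and (S4) can be ignored when $\beta=0$. By (S2), the span of every $x\in X_v$ lies in $I_v$. Write $X=\bigcup_vX_v$, and call the jobs of $\bigcup_vF_v$ *free*.

**Lemma 6.** *Every skeleton has the following properties.*

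*(a) If $v$ has children $v',v''$, then $S_v$ is the disjoint union of $X_v,F_v,S_{v'},S_{v''}$. The sets $X_v,F_v$, over all internal $v$, partition $J$.*

*(b) $S_v=\{j\notin P_v:W_{P_v}(j)\subset I_v\}$, and $W_{A_v}(j)=W_{P_v}(j)$ for all $j\in S_v$.*

*(c) For every job $j$ and internal node $u$,*
$$\rho_X(j)\le t_u\iff\rho_{A_u^+}(j)\le t_u,\qquad\delta_X(j)\ge t_u\iff\delta_{A_u^+}(j)\ge t_u.$$

*(d) $X$ is ordered, and $t_v\in W_X(j)\subset I_v$ for all $j\in F_v$.*

*Proof.* (a) For $j\in S_v\setminus X_v$, the window $W_{A_v^+}(j)$ is a nonempty subinterval of $I_v$. It either contains $t_v$ or lies in exactly one child interval.

Conversely, let $j\in S_{v'}\cup S_{v''}$. Then $j\notin A_v^+$ and $\rho_{A_v^+}(j)>a_v$. If $\rho_{A_v}(j)\ne\rho_{A_v^+}(j)$, then $j$ has a predecessor $x\in X_v\subseteq S_v$, and so $\rho_{A_v}(j)\ge\rho_{A_v}(x)>a_v$. Thus $\rho_{A_v}(j)>a_v$ in either case. Symmetrically $\delta_{A_v}(j)<b_v$, so $j\in S_v$.

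The partition of $J$ follows because $S_v=J$ at the root and $S_v=\emptyset$ at the leaves, whose intervals contain no integer.

(b) If $j\in S_v$, both ends of $W_{A_v}(j)$ lie in $I_v$. Any pins attaining them therefore belong to $P_v$, and $W_{P_v}(j)=W_{A_v}(j)$.

Conversely, suppose $j\notin P_v$ and $W_{P_v}(j)\subset I_v$. Then $W_{A_v}(j)\subset I_v$. If $j$ were in $A_v$, its span would lie in $I_v$, putting it in $P_v$. Hence $j\in S_v$.

(c) We prove the first equivalence; the second is symmetric. The forward implication holds because $A_u^+\subseteq X$.

Suppose $\rho_X(j)>t_u$. Among the pins $x\prec j$ with $e_x>t_u$, choose one whose node $w$ has minimum depth. If $x\notin A_u^+$, then $t_u\notin I_w$. Since $e_x\in I_w$, this gives $a_w\ge t_u$. Now $x\in S_w$ implies $\rho_{A_w}(x)>t_u\ge0$. So some $x'\in A_w$ satisfies $x'\prec x\prec j$ and $e_{x'}>t_u$, contrary to the choice of $x$. Hence $x\in A_u^+$ and $\rho_{A_u^+}(j)>t_u$.

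(d) Let $x\prec y$ be pins. If their nodes lie on one root-to-leaf path, apply (S2). Otherwise let $u$ be the lowest common ancestor of their nodes. If $x$ were in its right subtree and $y$ in its left, (a) would give $\rho_{A_u^+}(x)>t_u>\rho_{A_u^+}(y)$, contradicting monotonicity. So $x$ is on the left and $y$ on the right, and $e_x<t_u<s_y$.

The claim about $F_v$ follows from its definition and (c). ∎

### Rounded windows

Let $G_v$ be the set of cuts of nodes in the subtree of $v$ at distance less than $h$ from $v$. Then $|G_v|<q$, and
$$G_v\cap I_u\subseteq G_u\qquad\text{whenever $u$ is in the subtree of $v$}.\tag{3}$$
For $j\in F_v$, round its window inwards to this grid:
$$r_j=\min\{t\in G_v:t\ge\rho_X(j)\},\qquad d_j=\max\{t\in G_v:t\le\delta_X(j)\}.$$
By Lemma 6(d), these numbers exist and $r_j\le t_v\le d_j$.

**Lemma 7.** *If $j\prec j'$ are free, then $r_j\le r_{j'}$ and $d_j\le d_{j'}$.*

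*Proof.* Let $j\in F_v$, $j'\in F_w$ and $t=r_{j'}\in G_w$. Then $t\ge\rho_X(j')\ge\rho_X(j)$. If $t\ge t_v$, then $r_j\le t$.

Otherwise $t\in[\rho_X(j),t_v)\subset I_v$. Thus $I_v$ and $I_w$ meet, and one contains the other. If $w$ were a proper descendant of $v$, it would lie in the left subtree. That would give $\delta_X(j')<t_v\le\delta_X(j)$, which is impossible. So $v$ is in the subtree of $w$. By (3), $t\in G_v$, and again $r_j\le t$.

Reversing time and the order proves the claim about deadlines. ∎

### Plans

A *plan* is a skeleton together with an allocation of tokens to jobs, each token used at most once, such that:

- each pin $x$ receives exactly $p_x$ tokens, on machine $\mu_x$ and inside its span;
- each free job $j$ receives at most $p_j$ tokens, on any machines, inside $[r_j,d_j]$.

The allocation need not respect precedence among free jobs. Its *deficit* $D$ is $p(J)$ minus the number of allocated tokens. Define
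$$\mathrm{cost}=\frac1{\bar\sigma}\Bigl(D+m(1+3\beta)q^2\sum_v\Delta(F_v)\Bigr)+\sum_v\pi_v.\tag{4}$$

We show that a cheap plan exists, that a cheapest plan can be computed, and that every plan gives a schedule of makespan at most $T+\mathrm{cost}$.

## 4. A cheap plan exists

**Lemma 8.** *Every $U\subseteq J$ has a subset $Y$ with $|Y|\le K$ such that the set*
$$F=\{j\in U\setminus Y:\ j\text{ precedes no job of }Y\}$$
*satisfies $\Delta(F)\le p(Y\cup F)/K$. The same holds with the order reversed.*

*Proof.* Let $\ell(j)$ be the largest total size of a chain in $U$ starting with $j$. For integers $i\ge0$, put
$$Y_i=\{j\in U:\ell(j)-p_j\le i<\ell(j)\}.$$
Let $k$ be the least index with $|Y_k|\le K$, and take $Y=Y_k$.

A job with $\ell(j)\le k$ precedes no job of $Y$, because $\ell$ decreases along $\prec$. A job with $\ell(j)-p_j>k$ has a successor $j'\in U$ with $\ell(j')=\ell(j)-p_j>k$, and repeating this step reaches $Y$. Thus $F=\{j\in U:\ell(j)\le k\}$, and $\Delta(F)\le k$.

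For $i<k$ we have $Y_i\subseteq Y\cup F$. Each job $j$ lies in exactly $p_j$ of the sets $Y_i$. Hence
$$Kk\le\sum_{i<k}|Y_i|\le p(Y\cup F).\qquad∎$$

**Proposition 9.** *If there is a reference schedule with horizon $T$, there is a plan of cost at most $2\epsilon T$.*

*Proof.* We build the skeleton from the root down. Every pin takes its machine and span from the reference schedule. Consequently all pin sets are ordered, (S3) holds, and every window of a job contains its reference span.

At each node we first choose the cut and then the pins. We begin by describing the choice of pins for an arbitrary cut $t=t_v$.

**Choosing the pins.** Let
$$Q=\{j\in S_v:\operatorname{dist}(t,[s_j,e_j])<g_j\}.$$
Let $X^0$ consist of the $K$ largest jobs of $Q$, or of all of $Q$ if $|Q|<K$. Let $\pi_v$ be the largest $g_j$ with $j\in Q\setminus X^0$, or zero if there is no such job. By (2),
$$\pi_v\le\frac{m\beta\,p(X^0)}{K\bar\sigma}.\tag{5}$$
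Every job pinned below $v$ will belong to $S_v\setminus X^0$. Such a job is either outside $Q$ or has $g_j\le\pi_v$. This gives (S4).

Apply Lemma 8 to
$$U^-=\{j\in S_v\setminus X^0:\ s_j<t,\ t\in W_{A_v\cup X^0}(j)\},$$
obtaining sets $X^-$ and $F^-$. Then apply its reversed form to
$$U^+=\{j\in S_v\setminus X^0:\ s_j\ge t,\ t\in W_{A_v\cup X^0\cup X^-}(j)\},$$
obtaining $X^+$ and $F^+$. Set $X_v=X^0\cup X^-\cup X^+$. Then $|X_v|\le3K$ and (S2) holds.

We claim that $F_v=F^-\cup F^+$. Let $j\in S_v\setminus X_v$.

- If $s_j<t$, a window of $j$ misses $t$ exactly when a pinned successor starts before $t$. All pins of $X^-$ start before $t$, and no pin of $X^+$ does. So $j\in F_v$ exactly when $j\in U^-$ and $j$ precedes no job of $X^-$.
- If $s_j\ge t$, a window of $j$ misses $t$ exactly when a pinned predecessor ends after $t$. All pins of $X^+$ end after $t$. So $j\in F_v$ exactly when $j\in U^+$ and $j$ succeeds no job of $X^+$.

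This proves the claim, and therefore
$$\Delta(F_v)\le\Delta(F^-)+\Delta(F^+)\le p(X_v\cup F_v)/K.\tag{6}$$

**Choosing the cuts.** Once $X_v$ is chosen, define a measure $\nu_v$ on the integers:

- Each pin of $X_v$ puts mass $1/(6K)$ at each endpoint of its span.
- Each reference token of a job in $F_v$ contributes mass $1/p(F_v)$. If its slot is $[\tau,\tau+1]$, the mass is placed at $\tau$ when $\tau<t_v$, and at $\tau+1$ otherwise.

The total mass is at most 2. Put $\lambda=2-2/h\ge1$, and define measures
$$\Phi_{\mathrm{root}}=0,\qquad\Phi_u=\lambda\Phi_v+\nu_v\quad\text{for each child $u$ of $v$}.$$
The measure $\Phi_v$ depends only on the proper ancestors of $v$. Choose $t_v$ as a weighted median of $\Phi_v$ in $I_v$. Since the child intervals are open, each has $\Phi_v$-mass at most $\Phi_v(I_v)/2$.

By induction, $\Phi_u(I_u)\le2h$ at every node, because $(\lambda/2)\cdot2h+2=2h$.

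This has two consequences. First, every pin of $P_u$ contributes at least $1/(6K)$ to $\Phi_u(I_u)$. So $|P_u|\le12hK$, which completes (S1).

Second, let $u$ be exactly $h$ levels below $v$. Then $\Phi_u\ge\lambda^{h-1}\nu_v$, and $\lambda^{h-1}=2^{h-1}(1-1/h)^{h-1}\ge q/6$. Hence
$$\nu_v(I_u)\le12h/q\le\epsilon/2.\tag{7}$$

**Allocating tokens.** Pins keep their reference tokens. For each $v$, we redistribute the reference tokens of $F_v$ among the jobs of $F_v$.

Let $\kappa=\lfloor\epsilon\,p(F_v)/2\rfloor$. List those tokens that lie before $t_v$ as $z_1,z_2,\dots$, in order of their slots. Whenever $z_{i+\kappa}$ exists, give it to the job $j$ that originally owned $z_i$.

We claim that $z_{i+\kappa}$ lies in $[r_j,t_v]$. This is clear if $\rho_X(j)\in G_v$, since then $r_j=\rho_X(j)\le s_j$. Otherwise the integer $\rho_X(j)$ lies in $I_u$ for a node $u$ exactly $h$ levels below $v$, and $r_j=b_u$. If the slot of $z_{i+\kappa}$ began before $r_j$, then the slots of all of $z_i,\dots,z_{i+\kappa}$ would begin in $[\rho_X(j),b_u)\subset I_u$. This would give
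$$\nu_v(I_u)\ge(\kappa+1)/p(F_v)>\epsilon/2,$$
contradicting (7).

Treat the tokens after $t_v$ symmetrically, shifting ownership towards $t_v$. At most $2\kappa\le\epsilon\,p(F_v)$ tokens are lost. Thus $D\le\epsilon\,p(J)$.

Finally, sum (5) and (6) over all nodes. By Lemma 6(a) and $p(J)\le\bar\sigma T$,
$$\mathrm{cost}\le\frac{p(J)}{\bar\sigma}\Bigl(\epsilon+\frac{m(1+3\beta)q^2+m\beta}{K}\Bigr)\le2\epsilon T.\qquad∎$$

## 5. Computing a cheapest plan

**Proposition 10.** *Let $N=nm(1+\beta)/\epsilon$ and $T\le7mn/\epsilon$. In time $N^{O(qK)}L^{O(1)}$ we can compute a plan of minimum cost, or decide that none exists.*

*Proof.* We use dynamic programming over intervals.

**Views.** The *view* of a node $v$ consists of:

1. the interval $I_v$ and the pins $P_v$;
2. the maximum of $t_w-\pi_w$ over proper ancestors with $t_w\le a_v$, and the minimum of $t_w+\pi_w$ over those with $t_w\ge b_v$, taken as $-\infty$ and $+\infty$ if there are none;
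3. the *look-ahead*: the top $h$ levels of the subtree of $v$, with their cuts and pin sets.

Suppose (S1)–(S4) hold at the proper ancestors of $v$. By Lemma 6(b), the view determines $S_v$ and $F_v$. It also lets us check the four conditions at $v$. For (S2), given $X_v\subseteq S_v$, we need only check that $X_v$ is ordered and that each $x\in X_v$ has its span in $W_{P_v}(x)$. Condition (S4) says that $[s_x-g_x,e_x+g_x]$ lies between the two numbers in item 2.

In a skeleton, the view also determines the rounded windows of $F_v$. Let $Y$ consist of $P_v$ and the pins in the look-ahead. For $j\in F_v$ and $t_u\in G_v$, Lemma 6(b) gives
$$\rho_{A_u^+}(j)\le\rho_Y(j)\le\rho_X(j).$$
By Lemma 6(c), $\rho_X(j)\le t_u$ if and only if $\rho_Y(j)\le t_u$. So $r_j$ can be computed with $Y$ in place of $X$, and likewise $d_j$. We discard views that fail a check or for which these values are undefined.

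**States.** For each machine $i$, divide $I_v$ at the points of $G_v$ and at the endpoints of the pins of $P_v$ on machine $i$. Call the pieces the *$i$-cells* of $v$. There are at most $mq+24hK$ cells over all machines.

A *state* is a view together with an integer $z(i,C)\in[0,\sigma_iT]$ for each $i$-cell $C$. This is the number of tokens of machine $i$ in $C$ that the subtree must leave for jobs of proper ancestors.

A state consists of $O(qK)$ items, each with $N^{O(1)}$ possible values. There are therefore $N^{O(qK)}$ states.

**Recurrence.** A leaf state has value 0 if its interval contains the requested number of tokens on every machine. Otherwise it has value $\infty$.

For an internal state, try every $\pi_v$ and every pair of child states consistent with it. Consistency means that items 1 and 2 of the children are those implied by the parent's view and $\pi_v$, and that the look-aheads agree on their common levels.

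For each choice, solve the following transportation problem. Each $i$-cell $C'$ of a child supplies at most $z(i,C')$ tokens. The consumers are:

- each $i$-cell $C$ of $v$, which needs exactly $z(i,C)$ tokens from the children's $i$-cells inside $C$;
- each $x\in X_v$, which needs exactly $p_x$ tokens from the children's $\mu_x$-cells inside its span;
- each $j\in F_v$, which takes at most $p_j$ tokens from any of the children's cells inside $[r_j,d_j]$.

Reject the choice if the problem is infeasible. Otherwise compute an integral solution minimizing the total shortfall $D_v$ of the jobs in $F_v$. The value of the choice is the sum of the two child values plus
$$\bigl(D_v+m(1+3\beta)q^2\Delta(F_v)\bigr)/\bar\sigma+\pi_v.$$

The value of a state is the minimum over its choices. Evaluate states in order of interval length. At the root, take $P_v=\emptyset$, $z=0$ and infinite bounds in item 2, and minimize over look-aheads.

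**Every solution gives a plan.** A finite root value gives a tree of consistent states. Each look-ahead then equals the actual top levels of its subtree. By induction from the root, the tree is a skeleton, so the computed rounded windows are correct.

Starting at the leaves, pass actual tokens upwards according to the transportation solutions. A token passed to a cell lies in that cell and on its machine, and each token goes to at most one consumer. This gives a plan whose cost is the root value.

**Every plan gives a solution.** Given a plan, take its views. At node $v$, let $z(i,C)$ count the tokens of machine $i$ in $C$ allocated to jobs in $X_w\cup F_w$, over the proper ancestors $w$ of $v$.

By (3), the children's $i$-cells refine those of $v$. No child cell has an endpoint of a rounded window of $F_v$ in its interior. Nor does a child's $\mu_x$-cell have an endpoint of a pin $x\in X_v$ in its interior. The allocation therefore induces feasible transportation solutions, whose shortfalls sum to $D$. So the root value is at most the cost of the plan. ∎

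## 6. From a plan to a schedule

The *capacity* of a collection of machine time is the amount of work it can perform. The next lemma uses the earliest-completion-time rule of [2].

**Lemma 11.** *Let $B\subseteq J$. Suppose finitely many time intervals are reserved on each machine, with total capacity at least $p(B)+m(1+\beta)\Delta(B)$. Then we can schedule $B$ in the reserved time, in polynomial time, without migration and respecting all precedence constraints and delays within $B$.*

*Proof.* Let $\omega$ be the end of the reserved time. Temporarily make all machines available after $\omega$ as well. Take the jobs in topological order, and for job $j$ set
$$R_j=\max\bigl(\{0\}\cup\{C_{j'}+g_{j'}:j'\in B,\ j'\prec j\}\bigr).$$
Place $j$ in the earliest unused available time after $R_j$, on the machine where it completes first. Call its completion time $C_j$.

By this choice, every machine has unused available capacity at most $p_j$ in $[R_j,C_j]$. Later placements preserve this property.

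Let $C$ be the last completion time. Starting from a job that completes at $C$, repeatedly pass to a predecessor attaining $R_j$. This gives a chain whose intervals $[R_j,C_j]$ and $[C_j,C_j+g_j]$ cover $[0,C]$. By (2), the unused available capacity in $[0,C]$ is at most
$$\sum_{j\text{ in the chain}}(mp_j+\bar\sigma g_j)\le m(1+\beta)\Delta(B).$$
The used capacity is $p(B)$. If $C>\omega$, the available capacity in $[0,C]$ would exceed the sum of these two amounts. Hence $C\le\omega$. ∎

**Proposition 12.** *Every plan can be converted in polynomial time into a schedule of makespan at most $T+\mathrm{cost}$.*

*Proof.* Run each pin on its allocated tokens.

Group the free jobs into *batches*, one for each rounded window that occurs. A batch lies within a single $F_v$. Indeed, a window shared by jobs of $F_v$ and $F_w$ gives $t_v\in I_w$ and $t_w\in I_v$, so $v=w$. Each $F_v$ contains at most $q^2$ batches, and therefore
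$$\sum_B\Delta(B)\le q^2\sum_v\Delta(F_v).\tag{8}$$

Let batch $B$ have window $[r_B,d_B]$ and $y_B$ allocated tokens. Let $f(t)$ be the total speed of the machines not running a pin at time $t$. The allocation shows that, for all $0\le a\le b\le T$,
$$\sum_{B:\,[r_B,d_B]\subseteq[a,b]}y_B\le\int_a^bf(t)\,dt.\tag{9}$$

**Assigning time to batches.** We assign each instant to at most one batch, which receives all machines not running a pin at that instant.

Take the batches in lexicographic order of $(d_B,r_B)$. Let $\alpha_B$ be the first unassigned instant at or after $r_B$. Let $\omega_B\ge\alpha_B$ be least such that the unassigned part of $[\alpha_B,\omega_B)$ has capacity $y_B$. Assign that part to $B$. Afterwards all of $[r_B,\omega_B)$ is assigned. The case $y_B=0$ is allowed and gives $\omega_B=\alpha_B$.

We show by induction that $\omega_B$ exists and is at most $d_B$. Earlier batches use only instants before $d_B$, so $\alpha_B\le d_B$. Let $a\le r_B$ be least such that $[a,r_B)$ is already fully assigned. An earlier batch $B'$ that uses time in $[a,d_B)$ has $r_{B'}\ge a$, because $[r_{B'},\omega_{B'})$ is fully assigned and $a$ is minimal. By (9), the unassigned capacity in $[a,d_B)$ is at least $y_B$. All of it lies in $[\alpha_B,d_B)$, which proves the claim.

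Suppose a job of $B$ precedes a job of another batch $B'$. By Lemma 7, $B$ is handled first and $r_B\le r_{B'}$. Since $[r_B,\omega_B)$ is then fully assigned,
$$\omega_B\le\alpha_{B'}.\tag{10}$$

**Inserting pauses.** Put $g_B=\max_{j\in B}g_j$. For each batch, insert the following pauses, with positions referring to the original time axis:

1. an idle pause of length $g_B$ at $\alpha_B$;
2. a pause of length $\bigl(p(B)-y_B+m(1+\beta)\Delta(B)\bigr)/\bar\sigma$ at $\omega_B$, during which all machines are reserved for $B$;
3. an idle pause of length $g_B$ at $\omega_B$.

Pauses at the same instant are arranged in batch order, and within one batch in the order listed. Also insert an idle pause of length $\pi_v$ at every cut $t_v$.

Batch $B$ now owns capacity $p(B)+m(1+\beta)\Delta(B)$, all of it between its two idle pauses. Schedule it there by Lemma 11.

By (2), $g_B\le m\beta\Delta(B)/\bar\sigma$. The total inserted length is thus at most
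$$\frac1{\bar\sigma}\Bigl(D+m(1+3\beta)\sum_B\Delta(B)\Bigr)+\sum_v\pi_v.$$
By (4) and (8), this is at most the cost of the plan.

**Feasibility.** Each job uses one machine, and no machine time is used twice. It remains to check the precedence constraints and delays.

Pairs within one batch are handled by Lemma 11. For pairs in different batches, (10) and the ordering of the pauses put the earlier batch's last idle pause between the two jobs. It is long enough by (2).

If a pin $x$ precedes $j\in B$, then $e_x\le r_B\le\alpha_B$, so the first idle pause of $B$ separates them. If $j\in B$ precedes a pin $x$, then $\omega_B\le d_B\le s_x$, so its last idle pause does.

Finally, let $x\prec y$ be pins. Lemma 6(d) gives $e_x\le s_y$. Suppose their machines differ, and let $v$ be the highest node whose cut lies in $[e_x,s_y]$. Then $[e_x,s_y]\subset I_v$. So each of $x,y$ either belongs to $P_v\cup X_v$ or is pinned at a proper descendant of $v$.

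If both belong to $P_v\cup X_v$, (S3) gives the required delay. Otherwise, (S4) for one of them gives
$$s_y-e_x+\pi_v\ge\min(g_x,g_y)\ge c_{xy},$$
and the pause $\pi_v$ was inserted between them. ∎

## 7. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* Apply Lemma 5. For each integer $T\le7mn/\epsilon$, compute a cheapest plan, if there is one, and convert it by Proposition 12. Return the best schedule found. By Proposition 9, its makespan in the original instance is at most
$$(1+2\epsilon)(1+6\epsilon)\mathrm{OPT}\le(1+14\epsilon)\mathrm{OPT}.$$
Running the algorithm with $1/\lceil14/\epsilon\rceil$ in place of $\epsilon$ gives the stated ratio.

The running time is $N^{O(qK)}L^{O(1)}$, where
$$qK=O\bigl((1+\beta)m\epsilon^{-4}\log^3(1/\epsilon)\bigr).$$
If $n\ge m(1+\beta)/\epsilon$, then $N\le n^2$, as required. Otherwise, try every assignment to the $\min(m,n)$ fastest machines and every linear extension. By Lemma 4, one of these at most $n^{2n}$ greedy schedules is optimal, and this is also within the time bound. ∎

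*Proof of Corollary 2.* (a) Since sizes are at least 1, condition (1) holds with $\beta$ equal to the largest delay. Apply Lemma 4 to the output of Theorem 1. With unit speeds and integer data, the greedy schedule starts, preempts and completes jobs only at integer times. In particular, it does not preempt unit jobs.

(b) Only the case with migration remains. Gonzalez and Sahni [12] proved that independent jobs on $m$ related machines have an optimal migratory schedule with at most $2(m-1)$ preemptions.

In an optimal migratory schedule for our instance, the jobs processed between two consecutive completion times form an antichain. Apply their theorem to the work done in each such period. This gives an optimal schedule with at most $R=n(n+2m)$ processing intervals.

Replace each job by a chain of $M=\lceil mR/\epsilon\rceil$ equal pieces. At most $R$ pieces use more than one machine in this schedule. Move each of them into a pause on machine 1. The added time is at most $Rp(J)/(M\sigma_1)$, which is at most $\epsilon$ times the migratory optimum.

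Conversely, every schedule of the pieces is a migratory schedule of the original jobs. Now apply Theorem 1 to the pieces. ∎

## 8. Proof of Theorem 3

We use the following form of Khot's quasi-random PCP theorem. The vertices are the positions of the proof, and the edges are the verifier's query sets.

**Theorem (Khot [13]).** *For every $\xi>0$ there are constants $d$ and $\alpha>\alpha'>0$ with the following property. A randomized reduction running in time $2^{O(s^\xi)}$ maps a SAT instance of size $s$ to a hypergraph $(V,E)$, with repeated edges allowed and edges of size at most $d$, such that with high probability:*

- *(Yes) if the instance is satisfiable, some set of $|V|/2$ vertices contains at least $\alpha|E|$ edges;*
- *(No) otherwise, every set of $|V|/2$ vertices contains at most $\alpha'|E|$ edges.*

It suffices to turn this gap into a constant-factor gap in makespan, in polynomial time. A PTAS would then decide SAT in randomized time $2^{O(s^\xi)}$ for every $\xi>0$.

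Put $Z=|V||E|$ and $H=\lceil\alpha|E|\rceil\,|V|$. Create $|E|$ *vertex jobs* for each vertex and $|V|$ *edge jobs* for each edge, so there are $Z$ jobs of each kind. Every job of a vertex precedes every job of each edge containing it.

**Lemma 13.** *In the No case, let $D\ge0$. Suppose that at some time in a schedule at most $Z/2+9mD$ vertex jobs have finished and at least $H-3mD$ edge jobs have started. Then $D\ge(\alpha-\alpha')Z/(21dm)$.*

*Proof.* Let $U$ be the set of vertices all of whose jobs have finished. Then $|U|\le(1/2+9mD/Z)|V|$, and $U$ contains at least $(\alpha-3mD/Z)|E|$ edges.

While $|U|>|V|/2$, delete a vertex of minimum degree in the hypergraph induced by $U$. Each deletion loses at most $2d|E|/|V|$ edges. We end with at most $|V|/2$ vertices containing at least $(\alpha-21dmD/Z)|E|$ edges. This number is at most $\alpha'|E|$. ∎

### Part (a)

This is a gap version of the clique reduction of Lenstra and Rinnooy Kan [14]. Vertex jobs have size 1 and edge jobs have size 2.

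Add a sequence of *layers*, with every job of a layer preceding every job of the next. A *wall* is a layer of $m$ unit jobs. For $k\in\{1,2\}$, a *$k$-hole* is a layer of $m-1$ jobs of size $k$. The sequence has four groups of holes, in this order:

1. $Z/2$ 1-holes;
2. $H$ 2-holes;
3. $Z/2$ 1-holes;
4. $Z-H$ 2-holes.

Each hole is followed by a wall. The *nominal length* of a layer is the size of its jobs. The nominal lengths sum to $5Z$.

In the Yes case, fill the first group with the jobs of the good half of the vertices. Fill the second with the jobs of $\lceil\alpha|E|\rceil$ edges contained in that half. Fill the last two groups with the remaining vertex jobs and edge jobs. The makespan is $5Z$.

In the No case, take an optimal schedule, of makespan $5Z+D$. By rounding start times down, assume they are integers. Divide time at the completion times of the layers. Each layer gets a period of at least its nominal length, and there is a final period of nominal length zero.

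Call a period *loose* if it is longer than its nominal length. The total excess is $D$. Each loose period has excess at least 1 and nominal length at most 2, so the loose periods have total length at most $3D$. Hence at most $3mD$ vertex and edge jobs run during a loose period. Call the other vertex and edge jobs *good*.

In a period that is not loose, the layer's jobs run throughout. Such a wall leaves no machine free, and such a hole leaves one. Since preemption is forbidden, each good job lies within a single hole, and a good edge job fills a 2-hole.

There are $Z$ edge jobs and $Z$ 2-holes, so at most $3mD$ 2-holes lack a good edge job. At the end of the second group, at least $H-3mD$ edge jobs have therefore started. The vertex jobs finished by then comprise at most $Z/2$ good jobs in 1-holes, at most $6mD$ good jobs in 2-holes, and at most $3mD$ others.

Lemma 13 now shows that the makespan is at least
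$$5Z\Bigl(1+\frac{\alpha-\alpha'}{105dm}\Bigr).$$

### Part (b)

Take $m=2$ and make all jobs unit jobs. Vertex jobs have type 1 and edge jobs have type 2. Add a chain of $2Z$ jobs in four groups: $Z/2$ of type 2, then $H$ of type 1, then $Z/2$ of type 2, then $Z-H$ of type 1.

As in Davies et al. [15], we use large delays to force machine assignments. Add jobs $o_1,o_2$, where $o_i$ precedes every job of type $i$ with delay $4Z$. All other delays are zero.

In the Yes case, run $o_i$ and all jobs of type $i$ on machine $i$. Start the chain at time 1 and run it without interruption. Fill the machine opposite each group as in part (a). The makespan is $2Z+1$.

In the No case, consider a schedule of makespan $2Z+D<4Z$. The delays force all jobs of one type onto one machine. Each type has total size $2Z$, so the two types use different machines.

Let $t$ be the completion time of the second group of the chain. The lengths of the two parts of the chain give
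$$Z/2+H\le t\le Z/2+H+D.$$
By time $t$, the type-1 machine has done $H$ units of chain work, so at most $Z/2+D$ vertex jobs have finished. After $t$, the type-2 machine must still do $Z/2$ units of chain work. It has at most $2Z+D-t-Z/2\le Z-H+D$ time left for edge jobs, so at least $H-D$ edge jobs have started.

Lemma 13 gives $D\ge(\alpha-\alpha')Z/(42d)$. This is a constant-factor gap once $Z$ exceeds a constant, and smaller hypergraphs can be decided by enumeration. ∎
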